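\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mydef}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Pp}{\mathcal P}
\newcommand{\dist}{{\rm dist}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\title{Finite time explosion of all supercritical solutions of the
doubly parabolic Keller-Segel equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
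\maketitle

\begin{abstract}
We consider the parabolic-parabolic Keller-Segel system in the plane, without
degradation, with sensitivity $\chi$ and relaxation time $\theta$. When
$\theta\leq 1/2$ and $\chi>8\pi$, we prove that every solution with a finite
logarithmic moment explodes in finite time. No symmetry, concentration or low energy
is assumed. The range of $\theta$ is sharp: for each $\theta>1/2$, some solutions with
$\chi>8\pi$ are global. In that case we prove that all solutions explode above an
explicit threshold, which is less than $8.68\pi$ when $\theta=1$ and has the right
order, up to a logarithm, as $\theta\to\infty$. The proof shows that a global solution
would dissipate too much free energy, and excludes concentration in infinite time by
means of a quantization inequality for the mass of discs.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

This paper is about the formation of singularities in the parabolic-parabolic
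Keller-Segel model \cite{KS} of chemotaxis,
\begin{equation}\label{KS}
\begin{cases}
\partial_t \rho_t = \Delta \rho_t-\chi \nabla \cdot (\rho_t\nabla c_t),
& t>0,\quad x\in\R^2,\\[3pt]
\theta \partial_t c_t = \Delta c_t+\rho_t, & t>0, \quad x\in\R^2.
\end{cases}
\end{equation}
The probability density $\rho_t$ describes a population of cells, which climb the
gradient of the concentration $c_t$ of a substance that they produce. The sensitivity
$\chi>0$ measures the attraction and $\theta>0$ is the relaxation time of the
substance. This is the normalization of Fournier-Toma\v sevi\'c \cite{FT}, with death
rate $\lambda=0$. In the other usual normalization, the sensitivity is $1$ and $\chi$
is the total mass.

\medskip

When $\theta=0$, solutions are global if $\chi<8\pi$, and {\it all} of them explode if
$\chi>8\pi$, see Blanchet-Dolbeault-Perthame \cite{BDP}. The explosion comes from the
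identity $\frac{\dd}{\dd t}\int|x|^2\rho_t=4-\frac{\chi}{2\pi}$. When $\theta>0$,
solutions are still global if $\chi<8\pi$, see Calvez-Corrias \cite{CC}, but the second
moment no longer obeys a closed equation. Moreover, Biler-Corrias-Dolbeault \cite{BCD}
found global solutions with $\chi>8\pi$ when $\theta$ is large. Two questions arise.
For which $\theta$ does the dichotomy at $8\pi$ survive? For the other values of
$\theta$, is there still a sensitivity above which all solutions explode? We answer
both.

\medskip

Let $g_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$ and $K_t=\theta^{-1}g_{t/\theta}$. The space
$\Pp(\R^2)$ of probability measures carries the weak topology. We use the weak
solutions of \cite{FT}, with a condition saying that no explosion has occurred.

\begin{mydef}\label{def}
Let $\rho_0\in\Pp(\R^2)$, let $c_0\in L^p(\R^2)$ with $1\leq p<\infty$, and let
$T\in(0,\infty]$. A regular solution to \eqref{KS} on $[0,T)$ is a pair $(\rho,c)$ with
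the following properties. The family $\rho$ belongs to $C([0,T),\Pp(\R^2))$ and has a
bounded density on $[s,t]\times\R^2$ whenever $0<s<t<T$. For all $t\in(0,T)$,
$$
c_t=g_{t/\theta}*c_0+\int_0^t K_{t-s}*\rho_s\,\dd s
\qquad\hbox{and}\qquad \int_0^t\!\int|\nabla c_s|\rho_s\,\dd x\dd s<\infty .
$$
The first equation of \eqref{KS} holds against test functions in $C^2_b(\R^2)$.
\end{mydef}

Our threshold is
\begin{equation}\label{chis}
\chi^\sharp_\theta=
\begin{cases}
8\pi & \hbox{if } \theta\leq \frac12,\\[3pt]
\pi\theta\beta_\theta^4\,e^{2/\beta_\theta-1} & \hbox{if } \theta>\frac12,
\end{cases}
\qquad\hbox{where}\qquad \beta_\theta=\frac12+\sqrt{\frac14+\frac1\theta}.
\end{equation}
It is a continuous function of $\theta$. Here is the main result.

\begin{theorem}\label{main}
Let $\theta>0$ and $\chi>\chi^\sharp_\theta$. Let $\rho_0\in\Pp(\R^2)$ satisfy
$\int\log(1+|x|)\rho_0(\dd x)<\infty$ and let $c_0\in L^p(\R^2)$ for some
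$p\in[1,\infty)$. Then \eqref{KS} has no regular solution on $[0,\infty)$ with initial
condition $(\rho_0,c_0)$.
\end{theorem}

If $\rho_0$ and $\nabla c_0$ are bounded, the usual fixed point argument in
$L^1\cap L^\infty$ gives a regular solution on a maximal interval $[0,T_{\max})$, which
can be continued as long as $\|\rho_t\|_\infty$ stays bounded. This gives the following
reformulation.

\begin{cor}
In the setting of Theorem~\ref{main}, assume that $\rho_0$ and $\nabla c_0$ are
bounded. Then $T_{\max}<\infty$ and $\limsup_{t\uparrow T_{\max}}\|\rho_t\|_\infty=\infty$.
\end{cor}

This applies, for instance, when $c_0=0$ and $\rho_0$ is a Gaussian density of
arbitrarily large variance. The value $\frac12$ in \eqref{chis} cannot be improved.

\begin{proposition}\label{sharp}
For each $\theta>\frac12$, there is $\chi>8\pi$ such that \eqref{KS} has a regular
solution on $[0,\infty)$ whose initial data are positive and bounded, with Gaussian
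tails.
\end{proposition}

Thus {\it all solutions with $\chi>8\pi$ explode if and only if $\theta\leq\frac12$.}

\paragraph{About the threshold.}
Let $\chi^*_\theta$ be the supremum of those $\chi$ for which some initial condition as
in Theorem~\ref{main} gives a global regular solution. By \cite{CC} and the above
results, $\chi^*_\theta=8\pi$ if $\theta\leq\frac12$, and
$8\pi<\chi^*_\theta\leq\chi^\sharp_\theta$ otherwise. For the standard choice
$\theta=1$, we get $8\pi<\chi_1^*<8.68\pi$. For $\theta>1$, the self-similar solutions
of \cite[Section~2]{BCD} give the lower bound in
$$
\frac{4\pi(\theta-1)}{e\log\theta}\leq\chi^*_\theta\leq\chi^\sharp_\theta,
$$
and $\chi^\sharp_\theta\sim e\pi\theta$ as $\theta\to\infty$. We do not determine
$\chi^*_\theta$ exactly when $\theta>\frac12$. The proof uses the scale invariance of
\eqref{KS}, and so does not cover a positive death rate.

\medskip

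The solutions of Proposition~\ref{sharp} belong to the self-similar family of
\cite{BCD}. There it is proved that this family has $\chi\leq 8\pi$ if
$\theta\leq\frac12$, and that it exceeds $8\pi$ if $\theta>16.12$. The transition is
located numerically near $0.63$, and \cite[Theorem~4]{BCD} states that it lies strictly
above $\frac12$. Proposition~\ref{sharp} shows that this strict inequality should be an
equality. The excess over $8\pi$ is due to a logarithmically divergent term with
coefficient $2\theta-1$, which is hard to detect numerically.
Theorem~\ref{main} does not depend on Proposition~\ref{sharp}.

\paragraph{References.}
Global existence for $\chi\leq8\pi$ is studied in \cite{CC}, Mizoguchi \cite{M13} and
Hosono \cite{Ho}. For any given $\chi$, Biler-Guerra-Karch \cite{BGK} and
Corrias-Escobedo-Matos \cite{CEM} obtain global solutions when $\theta$ is large and
$c_0$ is small. Fournier-Toma\v sevi\'c \cite{FT,FT2} derive \eqref{KS} from particle
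systems when $\chi$ is small, and point out in \cite{FT} how little is known about
explosion. Theorem~\ref{main} shows that when $\chi>\chi^\sharp_\theta$, such a
derivation cannot lead to a solution that is regular for all times.

\medskip

Herrero-Vel\'azquez \cite{HV} built exploding radial solutions in a disc, and Schweyer
\cite{Sc} did so in the plane for $\chi$ slightly above $8\pi$. Mizoguchi
\cite{M20a,M20b} proved explosion in the plane for every $\chi>8\pi$, for radial data
satisfying a condition on their free energy. In bounded domains, Horstmann-Wang
\cite{HW} obtained unbounded solutions without symmetry, away from a discrete set of
masses, without deciding whether the explosion time is finite.
Biler-Boritchev-Brandolese \cite{BBB} showed, for two modified systems, that some data
of size of order $\theta$ explode. All these results concern particular classes of
initial conditions. We know of no earlier result giving a single pair $(\theta,\chi)$,
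with $\theta>0$, for which all solutions of \eqref{KS} explode, even among radial ones.

\medskip

Several of our tools have precedents. Bounding the free energy from below in terms of
its dissipation is the method of Winkler \cite{W}, used for radial solutions. Small
local mass is known to prevent explosion, see Nagai-Senba-Suzuki \cite{NSS}.
Quantization of mass in multiples of $8\pi$ goes back to Brezis-Merle \cite{BM} and
Li-Shafrir \cite{LS} for the Liouville equation; see Chen-Li-Wang \cite{CLW} for the
parabolic-elliptic system. The test function of Section~\ref{sec:nc} is suggested by
the role of Bessel processes in Fournier-Jourdain \cite{FJ}.

\paragraph{Strategy.}
Assume that the solution is global and, for this discussion, that $c_0=0$. Set
$n=\chi\rho$ and $u=\chi c$. The free energy
$\Ff=\int(n\log n-nu+\frac12|\nabla u|^2)$ decreases at rate
$\Dd=\int n|v|^2+\theta\int(\partial_tu)^2$, where $v$ is the velocity of the cells.
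A self-similar solution has $\Dd=\chi/t$. On the other hand, if all the cells stood
still at the origin, we would have $\partial_t u=\chi K_t$ and $\Dd=\chi^2/(8\pi t)$,
which is larger exactly when $\chi>8\pi$. Moving the cells may reduce the second term
of $\Dd$, but it has a cost in the first one. We show in Proposition~\ref{diss} that
when $\chi>\chi^\sharp_\theta$, whatever the motion,
$$
a:=\int_1^T\Dd\,\dd t\geq\kappa\log T-C\qquad\hbox{for some }\kappa>\chi .
$$
After the parabolic rescaling that maps $T$ to $1$, the free energy is therefore
negative and of order $a$.

\medskip

This forces concentration, and the main difficulty is to show that the concentration
cannot take infinite time. The dangerous scenario consists of several peaks of mass
$8\pi$. They attract each other, but a very thin peak is held in place by its own
chemical trail, so that such a configuration dissipates very little. We prove in
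Proposition~\ref{nc} that very thin peaks do not last. Near such a peak, the distance
from a cell to the peak behaves like a Bessel process of negative dimension, so the
peak absorbs the surrounding cells. But its mass is quantized with great precision, and
cannot increase. It follows that $\|n\|_\infty\leq\exp(a^C)$ at some time where the
dissipation is at most polynomial in $a$. This crude bound is enough:
Proposition~\ref{low} turns it into $\Ff\geq-C\log a$, a contradiction.

\paragraph{Key functional inequality.}
For smooth functions $n>0$ and $u$ on $\R^2$, set
$$
\Ee(n,u)=\int n|\nabla u-\nabla\log n|^2+\int(\Delta u+n)^2 .
$$
We write $n(U)=\int_U n$, and $B(x,r)$ is an open disc. The quantization comes from the
following inequality.

\begin{lemma}\label{key}
Fix $x_0\in\R^2$ and set $m(r)=n(B(x_0,r))$. For all $r>0$,
$$
\dist\big(m(r),8\pi\Z\big)\leq 3r\,m'(r)+8r\sqrt{\Ee(n,u)} .
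$$
\end{lemma}

Nothing is assumed about the number or the sizes of the peaks inside the disc.

\paragraph{Plan of the paper.}
Section~\ref{sec:main} contains the lower bound on the dissipation. In
Section~\ref{sec:loc} we rescale the solution and prove some local estimates.
Thin peaks are excluded in Section~\ref{sec:nc}, and the free energy is bounded from
below in Section~\ref{sec:low}. Theorem~\ref{main} and Proposition~\ref{sharp} are
proved in Section~\ref{sec:conc}, and Lemma~\ref{key} in Appendix~\ref{sec:app}.

\section{Main computation}\label{sec:main}

Until the end of the proof of Theorem~\ref{main}, we adopt its assumptions and suppose
that $(\rho,c)$ is a regular solution on $[0,\infty)$. Constants $C$ may depend on
$\chi$, $\theta$ and this solution.

\medskip

Testing the equation with truncations of $\log(1+|x|^2)$ shows that the logarithmic
moment of $\rho_t$ is locally bounded in time. For $0<s<t$, the field $\nabla c$ is
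bounded on $[s,t]\times\R^2$. The standard bootstrap on the two Duhamel formulas then
shows that $t\mapsto\rho_t$ is $C^1$ from $(0,\infty)$ to $W^{k,1}\cap W^{k,\infty}$
for all $k$, and $\rho_t>0$ by the strong maximum principle. Since $c_1\in L^p$, we may
take $1$ as the new origin of time. These properties then hold on $[0,\infty)$, and
$\nabla c_0$ is bounded. We set
$$
n_t=\chi\rho_t,\qquad u_t=\int_0^tK_{t-s}*n_s\,\dd s,\qquad
b_t=\chi\nabla g_{t/\theta}*c_0,
$$
as well as $V=\nabla u+b$ and $v=V-\nabla\log n$. Then $\int n_t=\chi$, $u\geq0$,
$u\in C^1([0,\infty),H^k)$ for all $k$, and
\begin{equation}\label{sys}
\partial_tn=\Delta n-\nabla\cdot(nV)=-\nabla\cdot(nv),\qquad
\theta\partial_tu=\Delta u+n .
\end{equation}
Since $\|K_t\|_2\leq Ct^{-1/2}$ and $\|b_t\|_\infty\leq C(1+t)^{-1/2-1/p}$,
\begin{equation}\label{ub}
\|u_t\|_2\leq C\sqrt t,\qquad \|b_t\|_\infty\leq \frac C{\sqrt t},\qquad
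\int_0^\infty\|b_t\|_\infty^2\dd t\leq C .
\end{equation}
We introduce
$$
\Ff(t)=\int\Big(n_t\log n_t-n_tu_t+\frac12|\nabla u_t|^2\Big),\qquad
\Dd(t)=\int n_t|v_t|^2+\theta\int(\partial_tu_t)^2,
$$
and $A(t)=\int_1^t\Dd(s)\dd s$. Distinguishing whether $n\geq(1+|x|)^{-3}$ or not, and
using $n\log^-n\leq Cn^{3/4}$ in the second case, we see that
\begin{equation}\label{neg}
\int n_t\log^-n_t\leq C+3\int n_t\log(1+|x|).
\end{equation}
In particular $\Ff(t)$ is finite.

\begin{lemma}\label{energy}
For all $t\geq1$, we have $A(t)<\infty$ and $\Ff(t)\leq\Ff(1)-A(t)+C\sqrt{A(t)}$.
\end{lemma}

\begin{proof}
For $\eta\in(0,1)$, \eqref{sys} gives
$$
\frac{\dd}{\dd t}\int\Big[n\log(n+\eta)+\eta\log\Big(1+\frac n\eta\Big)\Big]
=-\int\frac{|\nabla n|^2}{n+\eta}+\int\frac n{n+\eta}V\cdot\nabla n .
$$
We integrate in time and let $\eta\to0$, by monotone convergence in the first term on
the right and by dominated convergence elsewhere. Hence $\int|\nabla n|^2/n$ and $\Dd$
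are locally integrable in time, and
$\frac{\dd}{\dd t}\int n\log n=\int nv\cdot\nabla\log n$. Also,
$$
\frac{\dd}{\dd t}\int\Big(-nu+\frac12|\nabla u|^2\Big)
=-\int nv\cdot\nabla u-\theta\int(\partial_tu)^2 .
$$
Thus $\Ff'=-\Dd+\int nv\cdot b$. We conclude by the Cauchy-Schwarz inequality and
\eqref{ub}.
\end{proof}

The same inequality and \eqref{sys} show that, for $s\leq t$ and any Lipschitz function
$\phi$ with at most logarithmic growth,
\begin{equation}\label{tr}
\Big|\int\phi\,(n_t-n_s)\Big|\leq\|\nabla\phi\|_\infty
\Big(\chi(t-s)\int_s^t\Dd\Big)^{1/2}.
\end{equation}
The next result is the only place where the assumption $\chi>\chi^\sharp_\theta$ is
needed.

\begin{proposition}\label{diss}
There is $\kappa>\chi$ such that $A(T)\geq\kappa\log T-C$ for all $T\geq1$.
\end{proposition}

\begin{proof}
We fix two parameters $\beta,k>0$ and write $z=|x|^2/(4t)$.

\medskip

{\it Step 1.} Let $\Theta(z)=2z$ for $z\leq k$ and $\Theta(z)=2k+2k\log(z/k)$ for
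$z\geq k$. The function $\Phi_t(x)=\Theta(z)\geq0$ satisfies
$\partial_t\Phi=-z\Theta'/t$ and $|\nabla\Phi|^2=z(\Theta')^2/t$. Since
$|v|^2\geq v\cdot\nabla\Phi-\frac14|\nabla\Phi|^2$,
$$
\int n|v|^2\geq\frac{\dd}{\dd t}\int n\Phi
+\frac1t\int nz\Big(\Theta'-\frac{(\Theta')^2}4\Big)
\geq\frac{\dd}{\dd t}\int n\Phi+\frac1t\int n\min\{z,k\}.
$$

{\it Step 2.} Let $\psi_t(x)=\frac{1+\theta\beta}{2\theta\beta}\,\frac kt\,e^{-z/\beta}$,
which solves $\partial_t\psi=\beta\Delta\psi$. By \eqref{sys},
$$
\frac{\dd}{\dd t}\int u\psi=\int\psi\,\partial_tu+\beta\int\psi\Delta u
=(1+\theta\beta)\int\psi\,\partial_tu-\beta\int n\psi .
$$
Since $(\partial_tu)^2\geq2\psi\,\partial_tu-\psi^2$ and
$\int e^{-2z/\beta}\dd x=2\pi\beta t$, we obtain
$$
\theta\int(\partial_tu)^2\geq\frac{2\theta}{1+\theta\beta}\frac{\dd}{\dd t}\int u\psi
+\frac kt\int ne^{-z/\beta}-\frac{\pi(1+\theta\beta)^2k^2}{2\theta\beta\, t}.
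$$

{\it Step 3.} Let $\mu=\min_{z\geq0}(z+ke^{-z/\beta})$. As $\mu\leq k$, we have
$\min\{z,k\}+ke^{-z/\beta}\geq\mu$. We add the two inequalities, integrate over $[1,T]$
and discard $\int n_T\Phi_T\geq0$ and $\int u_T\psi_T\geq0$. This gives
$A(T)\geq\kappa\log T-C$, with
$$
\kappa=\chi\mu-\frac{\pi(1+\theta\beta)^2k^2}{2\theta\beta}.
$$
If $\theta\leq\frac12$, we take $\beta=1/\theta$ and $k=2$. Then $k\leq\beta$, so that
$\mu=2$ and $\kappa=2\chi-8\pi>\chi$. If $\theta>\frac12$, we take
$\beta=\beta_\theta\in(1,2)$, which satisfies $1+\theta\beta=\theta\beta^2$, and
$k=\beta e^{1/\beta-1/2}>\beta$. Then $\mu=\beta+\beta\log(k/\beta)=1+\frac\beta2$ and
$\kappa=\chi+\frac\beta2(\chi-\chi^\sharp_\theta)>\chi$.
\end{proof}

\section{Rescaling and local estimates}\label{sec:loc}

We first select a time window, by the growth argument of Borel \cite{Bo}: there are
arbitrarily large $T$ such that
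\begin{equation}\label{borel}
A\big(T(1+a^{-3})\big)\leq a+\frac1a,\qquad\hbox{where } a=A(T).
\end{equation}
Otherwise, for $T_0$ large, the sequence $T_{i+1}=T_i(1+A(T_i)^{-3})$ would satisfy
$A(T_{i+1})^2\geq A(T_i)^2+2$. Then $\sum A(T_i)^{-3}<\infty$, so $(T_i)$ would be
bounded while $A(T_i)\to\infty$. This contradicts Lemma~\ref{energy}.

\medskip

From now on, $T$ is large and satisfies \eqref{borel}, so that $a$ is large too.
{\it Constants do not depend on $T$.} We replace $n_t(x)$, $u_t(x)$ and $b_t(x)$ by
$$
Tn_{Tt}(\sqrt Tx),\qquad u_{Tt}(\sqrt Tx),\qquad \sqrt T\,b_{Tt}(\sqrt Tx),
$$
without changing notation. The mass, the Duhamel formula for $u$ and
\eqref{sys}--\eqref{tr} are preserved. The new free energy is $\Ff(Tt)+\chi\log T$ and
the new dissipation is $T\Dd(Tt)$. We set $I=[1,1+a^{-3}]$ and $\Ee(t)=\Ee(n_t,u_t)$.

\begin{lemma}\label{window}
There is $\gamma>0$ such that, for $T$ large, the rescaled solution satisfies
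\begin{gather}
\log T\leq Ca,\qquad \int_{1/T}^{1+a^{-3}}\!\!\Dd\leq a+1,\qquad
\int_I\Dd\leq\frac1a,\qquad\int_I\Ee\leq\frac Ca,\label{H1}\\
\Ff(t)\leq-\gamma a\qquad\hbox{for all } t\in I,\label{H2}\\
\int n_t\log(1+|x|/a)\leq1\qquad\hbox{for all } t\in I,\label{H3}\\
n_{2/T}\geq T/C\qquad\hbox{on } B(0,3/\sqrt T).\label{H4}
\end{gather}
\end{lemma}

\begin{proof}
Proposition~\ref{diss} gives $\log T\leq(a+C)/\kappa$. Together with \eqref{borel} and
the bound $\Ee\leq C(\Dd+1)$ on $I$, this proves \eqref{H1}. By Lemma~\ref{energy},
$\Ff\leq-(1-\chi/\kappa)a+C\sqrt a$ on $I$, whence \eqref{H2}. At time $1/T$, the
integral in \eqref{H3} tends to $0$ as $T\to\infty$ by dominated convergence. By
\eqref{tr}, it then varies by at most $C/\sqrt a$. Finally, \eqref{H4} holds because
the original density at time $2$ is continuous and positive.
\end{proof}

Let $Q_h(t,x)=[t-h^2,t]\times\bar B(x,h)$. As in \cite[Remark~9]{FT}, we have
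$|\nabla K_s(x)|\leq C(s+|x|^2)^{-3/2}$, and similarly
$|\nabla^2K_s(x)|\leq C(s+|x|^2)^{-2}$. Integrating separately inside and outside
$Q_h(t,x)$, we deduce that for any nonnegative function $\nu_s(y)$ and any
$h\in(0,\sqrt t\,]$,
\begin{equation}\label{ker}
\int_0^t\!\int|\nabla K_{t-s}(x-y)|\nu_s(y)\dd y\dd s
\leq Ch\sup_{Q_h(t,x)}\nu+\frac Ch\sup_{s\leq t}\int\nu_s .
\end{equation}

\begin{lemma}\label{reg}
There is $\e_0\in(0,1)$ with the following property. If $t\geq2h^2$ and
$n_s(B(x,h))\leq\e_0$ for all $s\in[t-h^2,t]$, then $n\leq16/h^2$ on $Q_{h/2}(t,x)$ and
$|V_t|\leq C/h$ on $B(x,h/4)$.
\end{lemma}

\begin{proof}
We use a classical point-picking argument. Let $\varrho\in[0,h)$ maximize
$(h-\varrho)^2\max_{Q_\varrho(t,x)}n$, and let $(s,y)$ be a maximum point of $n$ in
$Q_\varrho(t,x)$. Set $l=n_s(y)^{-1/2}$ and $d=(h-\varrho)/2$. Then $n\leq4/l^2$ on
$Q_d(s,y)\subset Q_{\varrho+d}(t,x)$.

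Suppose that $l\leq d$. By \eqref{ker} and \eqref{ub}, $|V|\leq C/l$ on $Q_{l/2}(s,y)$.
Under such a bound on the drift, the local maximum estimate of Aronson-Serrin \cite{AS}
for the linear equation $\partial_tn=\Delta n-\nabla\cdot(nV)$ reads
$$
n_s(y)^2\leq\frac C{l^4}\iint_{Q_{l/2}(s,y)}n^2 .
$$
The left side is $l^{-4}$ and the right side is at most $C\e_0l^{-4}$. This is
impossible if $\e_0$ is small. Hence $d<l$, and
$(h/2)^2\max_{Q_{h/2}(t,x)}n\leq4d^2/l^2\leq4$. The bound on $V$ follows from
\eqref{ker} and \eqref{ub}.
\end{proof}

Next, an isolated peak attracts the cells around it.

\begin{lemma}\label{drift}
There is $\delta_0\in(0,1)$ with the following property. Let $t\in I$ and
$x,x_*\in\R^2$, with $r=|x-x_*|\in(0,\delta_0]$. Assume that for all
$s\in[t-r^2/\delta_0^2,t]$,
$$
n_s(B(x_*,\delta_0r))\geq7\pi\qquad\hbox{and}\qquad
n_s\big(B(x_*,r/\delta_0)\setminus B(x_*,\delta_0r)\big)\leq\delta_0 .
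$$
Then $|V_t(x)|\leq C/r$ and $(x-x_*)\cdot V_t(x)\leq-\frac{13}4$.
\end{lemma}

\begin{proof}
We take $x_*=0$ and $\delta_0\leq\min\{\e_0,\frac1{16}\}$. Lemma~\ref{reg} with $h=r/2$
gives $|V_t(x)|\leq C/r$ and $n\leq64/r^2$ on $Q_{r/4}(t,x)$. In the Duhamel formula
for $\nabla u_t(x)$, we write $n=n^1+n^2+n^3$. Here $n^1$ and $n^2$ are the
restrictions of $n$ to the times $s\geq t-r^2/\delta_0^2$ and, respectively, to
$|y|<\delta_0r$ and to $\delta_0r\leq|y|<r/\delta_0$. The constants below do not depend
on $\delta_0$.

By \eqref{ker} with $h=\sqrt{\delta_0}\,r$, the contribution of $n^2$ is at most
$C\sqrt{\delta_0}/r$. Since $n^3$ vanishes on $Q_{r/(2\delta_0)}(t,x)$, its
contribution is at most $C\delta_0/r$. In the contribution of $n^1$, replacing
$\nabla K_{t-s}(x-y)$ by $\nabla K_{t-s}(x)$ costs at most
$C\delta_0r\int_0^\infty(s+r^2)^{-2}\dd s=C\delta_0/r$. Finally,
$x\cdot\nabla K_s(x)\leq0$ and
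$$
\int_0^{r^2/\delta_0^2}x\cdot\nabla K_s(x)\dd s=-\frac1{2\pi}e^{-\theta\delta_0^2/4}.
$$
As $r|b_t|\leq C\delta_0$, we get
$x\cdot V_t(x)\leq-\frac72e^{-\theta\delta_0^2/4}+C\sqrt{\delta_0}$. It remains to
choose $\delta_0$ small.
\end{proof}

We turn to lower bounds on $n$, and set $\varphi(y)=(1-|y|^2)_+^3$.

\begin{lemma}\label{bump}
Let $\xi:[t_0,t_1]\to\R^2$ and $h:[t_0,t_1]\to(0,\infty)$ be Lipschitz. Assume that
$|V_t|+|\xi'(t)|+|h'(t)|\leq H/h(t)$ on $B(\xi(t),h(t))$ for a.e. $t$, for some
constant $H$. Then $J(t)=\int n_t(x)\varphi\big(\frac{x-\xi(t)}{h(t)}\big)\dd x$
satisfies
$$
J(t_1)\geq J(t_0)\exp\Big(-C_H\int_{t_0}^{t_1}\frac{\dd t}{h(t)^2}\Big).
$$
\end{lemma}

\begin{proof}
With $w=1-|y|^2\in[0,1]$, we have
$\Delta\varphi-H|\nabla\varphi|\geq w(24|y|^2-12w-6Hw)$. This is nonnegative for $w$
small, and so is at least $-C_H\varphi$ everywhere. By \eqref{sys},
$J'\geq-C_Hh^{-2}J$.
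\end{proof}

\begin{lemma}\label{tube}
Let $t_0\in I$, $x_0\in\R^2$, $\varrho\in(0,1)$ and
$\Lambda\geq a+|x_0|+\log(1/\varrho)$. Then
$$
n_{t_0}(B(x_0,2\varrho))\geq\exp(-C\Lambda^3).
$$
\end{lemma}

\begin{proof}
{\it Step 1.} We look for a tube that leads to $B(x_0,2\varrho)$ and contains little
mass. For $t\in[1/T,t_0]$ and $z\in B(0,1)$, set
$$
\omega(t)=\min\{t,\,t_0-t+\varrho^2\}^{1/2},\qquad
\xi_z(t)=\frac{(t-2/T)_+}{t_0-2/T}\,x_0+\omega(t)z .
$$
Then $|\omega'|=1/(2\omega)$ and $|\xi_z'|\leq2\Lambda+1/(2\omega)\leq5\Lambda/\omega$.
Moreover, $\int\omega^{-1}\dd t\leq C$ and, by \eqref{H1},
$\int\omega^{-2}\dd t\leq C\Lambda$. For $\delta\in(0,1)$, the function
$\mu_z(t)=\int n_t(x)\varphi\big(\frac{x-\xi_z(t)}{2\delta\omega(t)}\big)\dd x$
satisfies
$$
|\mu_z'|\leq\frac C{\delta\omega}\int_{B(\xi_z,2\delta\omega)}
n\Big(|v|+\Lambda+\frac1\omega\Big).
$$
For fixed $(t,x)$, the proportion of $z\in B(0,1)$ such that
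$|x-\xi_z(t)|<2\delta\omega(t)$ is at most $4\delta^2$. Hence, by \eqref{H1} and the
Cauchy-Schwarz inequality,
$$
\frac1\pi\int_{B(0,1)}\sup_t\mu_z(t)\,\dd z\leq4\chi\delta^2
+C\delta\int_{1/T}^{t_0}\Big(\frac{\sqrt\Dd+\Lambda}\omega+\frac1{\omega^2}\Big)\dd t
\leq C\delta\Lambda .
$$
We take $\delta=\delta_1/\Lambda$, for a small constant $\delta_1\leq\frac17$. There is
then $z$ such that $\xi=\xi_z$ satisfies $n_t(B(\xi(t),\delta\omega(t)))\leq\e_0$ for
all $t\in[1/T,t_0]$.

\medskip

{\it Step 2.} Let $h=\delta\omega/2$, let $t\in[2/T,t_0]$ and $s\in[t-h(t)^2,t]$. Then
$s\geq t/2$. Since $\omega^2$ is $1$-Lipschitz, $\omega(s)\geq\frac34\omega(t)$, and so
$|\xi(s)-\xi(t)|\leq7\Lambda h(t)^2/\omega(t)\leq h(t)/2$. Consequently
$B(\xi(t),h(t))\subset B(\xi(s),\delta\omega(s))$, and Lemma~\ref{reg} gives
$|V_t|\leq C/h(t)$ on $B(\xi(t),h(t)/4)$. We also have $|\xi'|+|h'|\leq C/h$.

We apply Lemma~\ref{bump} on $[2/T,t_0]$ with radius $h/4$. By \eqref{H4},
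$J(2/T)\geq\delta^2/C$. Since $\int h^{-2}\dd t\leq C\Lambda^3$ and
$J(t_0)\leq n_{t_0}(B(x_0,2\varrho))$, the result follows.
\end{proof}

\section{Exclusion of thin peaks}\label{sec:nc}

We use Lemma~\ref{key} in the following integrated form.

\begin{lemma}\label{quant}
There is $q=q(\chi)\geq2$ with the following property. Let $t\in I$, $x\in\R^2$,
$\eta\in(0,\frac12]$ and $R>0$, with $16R\sqrt{\Ee(t)}\leq\eta$. Then
$\dist(n_t(B(x,\varrho)),8\pi\Z)\leq\eta$ for some $\varrho\in[\eta^qR,R]$.
\end{lemma}

\begin{proof}
Set $m(r)=n_t(B(x,r))$ and $d(y)=\dist(y,8\pi\Z)$. If $d(m(r))>\eta$ on $[\eta^qR,R]$,
then Lemma~\ref{key} gives $d(m(r))\leq6rm'(r)$ on this interval. Therefore
$$
q\log\frac1\eta=\int_{\eta^qR}^R\frac{\dd r}r
\leq6\int_0^\chi\frac{{\bf 1}_{\{d(y)>\eta\}}}{d(y)}\dd y
\leq12\Big\lceil\frac\chi{8\pi}\Big\rceil\log\frac{4\pi}\eta,
$$
which is false if $q$ is large enough.
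\end{proof}

\begin{proposition}\label{nc}
There is a constant $C_*\geq3$ such that, for $T$ large, some $t_*\in I$ satisfies
$\Ee(t_*)\leq a^3$ and $\|n_{t_*}\|_\infty\leq\exp(a^{C_*})$.
\end{proposition}

\begin{proof}
We fix a small $\e\leq\min\{\frac1{10},\frac{\e_0}4,\frac{\delta_0}6\}$, independent of
$T$. In this proof, the constants $C$ do not depend on $\e$, while $C_*$ and the
meaning of ``$T$ large'' do.

\medskip

{\it Step 1.} We choose two scales and a time. For $i\geq0$, set $r_i=\exp(-a^{4^i})$
and
$$
\Pi_i(t)=\iint{\bf 1}_{\{r_{i+1}\leq|x-y|<r_i\}}n_t(x)n_t(y)\dd x\dd y .
$$
Since $\sum_i\Pi_i\leq\chi^2$, there is $i\leq\chi^2\e^{-5}$ such that
$\int_I\Pi_i\leq\e^5|I|$. We write
$$
r=r_i=e^{-\ell}\qquad\hbox{and}\qquad\sigma=r_{i+1}=e^{-\ell^4},\qquad
\hbox{where } \ell=a^{4^i}\geq a .
$$
Let $\Gg=\{t\in I:\Pi_i(t)\leq\e^2,\ \Ee(t)\leq a^3\}$. By averaging, we see that
\begin{equation}\label{center}
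\begin{array}{l}
\hbox{if $t\in\Gg$, any disc $U$ with $n_t(U)\geq\e$ contains a point $y$}\\
\hbox{such that $n_t(B(y,r)\setminus B(y,\sigma))\leq\e$.}
\end{array}
\end{equation}
By \eqref{H1}, $|I\setminus\Gg|\leq\e^3|I|+Ca^{-4}\leq2\e^3|I|$. By the
Hardy-Littlewood inequality, the set where the uncentered maximal function of
${\bf 1}_{I\setminus\Gg}$ is at least $\e^2$ has measure at most $C\e|I|$. If $\e$ is
small, we can thus pick $t_*\in\Gg$ outside this set and in the right half of $I$. Then
\begin{equation}\label{dense}
\hbox{for all $t\in[1,t_*)$, the interval $[t,t+\e^2(t_*-t)]$ meets $\Gg$.}
\end{equation}

We claim that $n_{t_*}(B(x,\sigma))\leq\e_0/2$ for all $x\in\R^2$. This will complete
the proof. Indeed, \eqref{tr} and \eqref{H1} then give
$n_s(B(x,\sigma/2))\leq\e_0/2+C/\sqrt a\leq\e_0$ for $s\in[t_*-\sigma^2/4,t_*]$, so
that $\|n_{t_*}\|_\infty\leq64/\sigma^2$ by Lemma~\ref{reg}. We now suppose that the
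claim is false.

\medskip

{\it Step 2.} By \eqref{center}, there is $x_*$ such that
$$
n_{t_*}(B(x_*,2\sigma))>\frac{\e_0}2\qquad\hbox{and}\qquad
n_{t_*}(B(x_*,r)\setminus B(x_*,\sigma))\leq\e .
$$
We write $B_\varrho=B(x_*,\varrho)$. Lemma~\ref{quant}, with $\eta=\e$ and $R=r$, gives
$M\in8\pi\Z$ such that $|n_{t_*}(B_\varrho)-M|\leq2\e$ for all $\varrho\in[\sigma,r]$.
Since $2\e\leq\e_0/2$, we have $M\geq8\pi$. By \eqref{H3}, it follows that
$|x_*|\leq a+1$.

We apply \eqref{tr} to cutoff functions between $B_{\varrho/2}$ and $B_\varrho$, and
between $B_\varrho$ and $B_{2\varrho}$. Since $\int_I\Dd\leq1/a$, we find that for
$s\in[1,t_*]$,
\begin{equation}\label{neck}
|n_s(B_\varrho)-M|\leq3\e\qquad\hbox{whenever}\quad
\max\{2\sigma,\,a^{-1/4}\sqrt{t_*-s}\}\leq\varrho\leq r/2 .
\end{equation}
Set $R_t=\sqrt{(t_*-t)/2}$. Let $t_0\in I$ be given by $R_{t_0}=r^2$. By \eqref{dense},
we can choose $t_1\in\Gg$ with $\sigma\leq t_*-t_1\leq2\sigma$. For $t\in[t_0,t_1]$, we
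have $\sqrt{\sigma/2}\leq R_t\leq r^2$. For $T$ large, \eqref{neck} thus implies the
assumptions of Lemma~\ref{drift} at all the points considered below, and
\begin{equation}\label{in}
|V_t(x)|\leq\frac C{|x-x_*|},\quad(x-x_*)\cdot V_t(x)\leq-\frac{13}4
\qquad\hbox{if } t\in[t_0,t_1],\ \ \frac{\e R_t}2\leq|x-x_*|\leq R_t .
\end{equation}

{\it Step 3.} At the times of $\Gg$, the mass of the peak is known much more precisely.
With $\eta=\sigma^{1/(4q)}$, we show that
\begin{equation}\label{fine}
n_t(B_{\e R_t/2})\geq M-\eta\quad\hbox{for all } t\in\Gg\cap[t_0,t_1],
\qquad\hbox{and}\qquad n_{t_1}(B_{R_{t_1}})\leq M+\eta .
\end{equation}
Note that $16\sigma^{1/4}a^{3/2}\leq\eta$, so that Lemma~\ref{quant} applies at any
time of $\Gg$, with this $\eta$ and any $R\leq\sigma^{1/4}$.

Let $t\in\Gg\cap[t_0,t_1]$. By \eqref{neck}, $n_t(B_{\e R_t/4})\geq M-3\e$. Let
$y\in B_{\e R_t/4}$ be given by \eqref{center}. As $B(y,r)\supset B_{\e R_t/4}$, we
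have $n_t(B(y,\sigma))\geq M-4\e$. By Lemma~\ref{quant}, there is
$\varrho\in[\sigma,\sigma^{3/4}]$ such that $n_t(B(y,\varrho))$ is within $\eta$ of
$8\pi\Z$. This mass is then at least $M-\eta$. Since
$B(y,\varrho)\subset B_{\e R_t/2}$, the first bound is proved.

Similarly, there is $\varrho\in[\sigma^{1/2},\sigma^{1/4}]$ such that
$n_{t_1}(B_\varrho)$ is within $\eta$ of $8\pi\Z$. By \eqref{neck}, it is within $\eta$
of $M$. The second bound follows, because $R_{t_1}\leq\sigma^{1/2}$.

\medskip

{\it Step 4.} We now follow the mass in excess of $M$ as $R_t$ shrinks. Let $\vartheta$
be the continuous function that vanishes outside $[\e^3,1]$, is affine on
$[\e^3,8\e^3]$ and on $[8\e^3,1]$, and has integral $1$. It satisfies
$0\leq\vartheta\leq3$. Set
$$
Z(\varrho)=1-\int_0^{\varrho^3}\vartheta,\qquad
\zeta_t(x)=Z\Big(\frac{|x-x_*|}{R_t}\Big),\qquad N(t)=\int n_t\zeta_t-M+\eta .
$$
The function $Z$ is $C^{1,1}$ and nonincreasing. It equals $1$ on $[0,\e]$, is at least
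$\frac12$ on $[0,4\e]$, and vanishes on $[1,\infty)$. With $\varrho=|x-x_*|/R_t$, we
deduce from \eqref{in} that
\begin{align*}
R_t^2(\partial_t+\Delta+V\cdot\nabla)\zeta
&=Z''+\frac{Z'}\varrho\Big(1+\frac{\varrho^2}4+(x-x_*)\cdot V\Big)\\
&\geq Z''-\frac{2Z'}\varrho=-9\varrho^4\vartheta'(\varrho^3)
\geq-C\e{\bf 1}_{\{\e\leq\varrho\leq2\e\}} .
\end{align*}
Hence, on $[t_0,t_1]$,
\begin{equation}\label{Np}
N'(t)\geq-\frac{C\e}{t_*-t}\,\alpha(t),\qquad\hbox{where}\quad
\alpha(t)=n_t(B_{2\e R_t}\setminus B_{\e R_t}).
\end{equation}

{\it Step 5.} Let $\bar N(t)=\sup\{N(t'):t'\in\Gg\cap[t,t_1]\}$. We show that
$\alpha(t)\leq C\bar N(t)$ for all $t\in[t_0,t_1]$. By \eqref{dense}, and since
$t_1\in\Gg$, there is $t'\in\Gg\cap[t,t_1]$ with $t'-t\leq2\e^2R_t^2$. For
$s\in[t,t']$, we have $\frac34R_t\leq R_s\leq R_t$. So \eqref{in} gives
$|V_s|\leq C/(\e R_t)$ on the annulus $\Gamma=B_{3\e R_t}\setminus B_{\e R_t/2}$.

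We cover $B_{2\e R_t}\setminus B_{\e R_t}$ by a universal number of discs of radius
$\e R_t/4$ centered in this set. At each center, we apply Lemma~\ref{bump} on $[t,t']$
with $h=\e R_t/2$. This yields $\alpha(t)\leq Cn_{t'}(\Gamma)$. On the other hand,
$\zeta_{t'}=1$ on $B_{\e R_t/2}$ and $\zeta_{t'}\geq\frac12$ on $\Gamma$. By
\eqref{fine}, $N(t')\geq\frac12n_{t'}(\Gamma)$, as required.

\medskip

{\it Step 6.} By \eqref{fine}, $N(t_1)\leq2\eta$. With \eqref{Np} and Step 5, this
gives
$$
\bar N(t)\leq2\eta+C\e\int_t^{t_1}\frac{\bar N(s)}{t_*-s}\dd s
\qquad\hbox{for all } t\in[t_0,t_1].
$$
By the Gronwall lemma, $\bar N(t_0)\leq2\eta\sigma^{-C\e}$. We may assume that $\e$ was
chosen with $C\e\leq1/(8q)$. Then
$$
\alpha(t_0)\leq C\sigma^{1/(8q)}=C\exp\Big(-\frac{\ell^4}{8q}\Big).
$$
But $B_{2\e r^2}\setminus B_{\e r^2}$ contains a disc $B(x_0,\e r^2/2)$ with
$|x_0|\leq a+2$. Lemma~\ref{tube}, with $\Lambda=5\ell$, shows that
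$\alpha(t_0)\geq\exp(-C\ell^3)$. Since $\ell\geq a$, the two bounds are incompatible for
$T$ large. This proves the claim of Step 1.
\end{proof}

\section{Lower bound on the free energy}\label{sec:low}

We recall the logarithmic Hardy-Littlewood-Sobolev inequality of Carlen-Loss \cite{CL}
and Beckner \cite{Be}. If $\nu\geq0$ is bounded and compactly supported, with mass
$m>0$, then
\begin{equation}\label{HLS}
\iint\nu(x)\nu(y)\log\frac1{|x-y|}\dd x\dd y
\leq\frac m2\int\nu\log\nu+\frac{m^2}2(1+\log\pi-\log m).
\end{equation}

\begin{proposition}\label{low}
Let $T$ be large, $t\in I$ and $L\geq a$. If $\Ee(t)\leq L$ and
$\|n_t\|_\infty\leq e^L$, then $\Ff(t)\geq-C\log L$.
\end{proposition}

\begin{proof}
We drop the index $t$ and set $f=\Delta u+n$ and $w=\nabla u-\nabla\log n$. Let $G$ be
the fundamental solution of $1-\Delta$. It is radial, and
$G(x)\leq\frac1{2\pi}\log^+\frac1{|x|}+C$. Moreover,
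$|\nabla G(x)|\leq C|x|^{-1}e^{-|x|/2}$, and $x\cdot\nabla G(x)\to-\frac1{2\pi}$ as
$x\to0$.

\medskip

{\it Step 1.} We show that $n(B(x_0,L^{-3}))\leq9\pi$ for all $x_0\in\R^2$. Since
$u-\Delta u=n+u-f$, we have $\nabla u=\nabla G*n+H$, with $H=\nabla G*(u-f)$. By the
Young inequality,
$$
\|H\|_L\leq\|\nabla G\|_{2L/(L+2)}\|u-f\|_2\leq CL^{3/2}.
$$
Also, $\|n\|_{L/(L-1)}\leq\|n\|_\infty^{1/L}\chi^{1-1/L}\leq C$. Hence
$\int n(|w|+|H|)\leq CL^{3/2}$.

Let $m(\varrho)=n(B(x_0,\varrho))$ and $\delta\in(0,\frac12)$. Among the radii
$\varrho=\delta^jL^{-2}$, with $0\leq j\leq\chi/\delta$, there is one such that
$m(\varrho/\delta)-m(\varrho)\leq\delta$. Let $X$ be a smooth vector field, equal to
$x-x_0$ on $B(x_0,\varrho)$ and vanishing outside $B(x_0,2\varrho)$, with
$|X|\leq2\varrho$ and $|\nabla X|\leq C$. Since
$\int n\nabla\cdot X=\int nX\cdot(w-\nabla u)$, we obtain
$$
\Big|\int n\nabla\cdot X+\iint\Xi(x,y)n(x)n(y)\dd x\dd y\Big|
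\leq C\varrho L^{3/2}\leq\frac C{\sqrt L},
$$
where $\Xi(x,y)=\frac12\nabla G(x-y)\cdot(X(x)-X(y))$. This function is bounded by $C$.
On $B(x_0,\varrho)^2$, it equals $-\frac1{4\pi}+o(1)$, uniformly as $L\to\infty$. If
$x$ or $y$ lies outside $B(x_0,\varrho/\delta)$, then $|\Xi|\leq C\delta$. The
remaining pairs have total mass at most $2\chi\delta$. Therefore
$$
\Big|2m(\varrho)-\frac{m(\varrho)^2}{4\pi}\Big|\leq C\delta+o(1).
$$
For $\delta$ a small constant and $L$ large, this gives $m(\varrho)\leq9\pi$, and
$\varrho\geq L^{-3}$.

\medskip

{\it Step 2.} We apply Lemma~\ref{quant} with $\eta=1/L$ and $R=L^{-3}$. By Step 1,
every disc of radius $l=L^{-3-q}$ has mass at most $8\pi+1/L$. So does every square $Q$
of side $l$, and \eqref{HLS} yields
$$
\iint_{Q\times Q}n(x)n(y)\log^+\frac1{|x-y|}
\leq\Big(4\pi+\frac1{2L}\Big)\int_Qn\log^+n+Cn(Q).
$$
We sum over the squares of a grid of mesh $l$, translated uniformly at random. Two
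points at distance $d$ lie in different squares with probability at most
$\min\{1,2d/l\}$, and $\min\{1,2d/l\}\log^+(1/d)\leq\log(2/l)$. Since
$\int n\log^+n\leq\chi L$, we conclude that
$$
\frac12\int n\,(G*n)\leq\frac1{4\pi}\iint n(x)n(y)\log^+\frac1{|x-y|}+C
\leq\int n\log^+n+C\log L .
$$

{\it Step 3.} Completing the square gives
$\int(-nu+\frac12|\nabla u|^2+\frac12u^2)\geq-\frac12\int n\,(G*n)$. By Step 2,
$$
\Ff(t)\geq-C\log L-\frac12\|u\|_2^2-\int n\log^-n .
$$
We have $\|u\|_2\leq C$ by \eqref{ub}, and $\int n\log^-n\leq C\log a\leq C\log L$ by
\eqref{neg} and \eqref{H3}.
\end{proof}

\section{Conclusion and discussion about the constants}\label{sec:conc}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that a regular solution exists on $[0,\infty)$. Take a large $T$ satisfying
\eqref{borel}, and let $t_*$ be given by Proposition~\ref{nc}. Proposition~\ref{low}
applies at time $t_*$ with $L=a^{C_*}$. Together with \eqref{H2}, it gives
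$$
-CC_*\log a\leq\Ff(t_*)\leq-\gamma a .
$$
Since $a$ can be taken arbitrarily large, this is a contradiction.
\end{proof}

It remains to show that the constant $\frac12$ in \eqref{chis} is optimal.

\begin{proof}[Proof of Proposition~\ref{sharp}]
For each $\alpha>0$, the system
\begin{equation}\label{ode}
zP'=-\Big(z+\frac S2\Big)P,\qquad S'+\theta S=P,\qquad P(0)=\alpha,\quad S(0)=0
\end{equation}
has a $C^1$ solution on $[0,\infty)$, positive on $(0,\infty)$. This is
\cite[Theorem~2]{BCD}, where the variable is $y=4z$ and $P=4\phi'$. Clearly
$P\leq\alpha e^{-z}$, and $S$ also decays exponentially. Set $m(z)=\int_0^zP$ and
$\chi=2\pi m(\infty)$. A direct computation shows that
$$
\rho_t(x)=\frac{P(z)}{2\chi(1+t)},\qquad
c_t(x)=\frac1\chi\int_z^\infty\frac{S(s)}{2s}\dd s,\qquad z=\frac{|x|^2}{4(1+t)},
$$
is a global regular solution of \eqref{KS} with Gaussian tails. We assume that
$m(\infty)\leq4$ for all $\alpha$, and look for a contradiction.

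\medskip

{\it Step 1.} Let $\Sigma(z)=\int_0^zS$, so that $S=m-\theta\Sigma\leq4$. Integrating
the first equation of \eqref{ode} over $(0,\infty)$ gives
$m(\infty)=\int zP+\frac12\int SP$. Hence
\begin{equation}\label{vir}
\int_0^\infty\Big(\frac\theta2\Sigma-z\Big)P\,\dd z
=\frac{m(\infty)(m(\infty)-4)}4\leq0 .
\end{equation}
Since $0\leq S\leq4$, the function $e^zP$ is nonincreasing and $z^2e^zP$ is
nondecreasing. Moreover,
$S(z)=\int_0^ze^{-\theta(z-s)}P(s)\dd s\geq e^{-\theta z}m(z)$.

\medskip

{\it Step 2.} Let $\alpha\to\infty$. The functions $\tilde P(y)=P(y/\alpha)/\alpha$ and
$\tilde S(y)=S(y/\alpha)$ satisfy $0<\tilde P\leq1$ and $0\leq \tilde S\leq y$, so they
are uniformly Lipschitz by \eqref{ode}. Any limit point solves
$y\tilde P'=-\tilde S\tilde P/2$ and $\tilde S'=\tilde P$, with $\tilde P(0)=1$ and
$\tilde S(0)=0$. It thus satisfies $y\tilde S'=\tilde S-\tilde S^2/4$, whence
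$\tilde S=4y/(4+y)$. Consequently, for each $k>0$,
$$
m(k/\alpha)\to\frac{4k}{4+k}\qquad\hbox{and}\qquad
\frac{P(1/\alpha)}\alpha\to\frac{16}{25}.
$$
By Step 1, $eP(1)\geq\alpha^{-2}P(1/\alpha)\geq1/(2\alpha)$ for $\alpha$ large, and
$\liminf_\alpha S(z)\geq4e^{-\theta z}$ for all $z>0$. By \eqref{ode} and the Fatou
lemma, for $z\in(0,1)$,
\begin{equation}\label{tail}
\liminf_{\alpha\to\infty}\frac{P(z)}{P(1)}
\geq\exp\Big(\int_z^1\frac{2e^{-\theta s}}s\dd s\Big)\geq\frac{e^{-2\theta}}{z^2}.
\end{equation}

{\it Step 3.} For $k>1$ and $k^2/\alpha\leq z\leq z_0<1$, we have
$\Sigma(z)\geq(1-\frac1k)e^{-\theta z_0}m(k/\alpha)\,z$. Since $2\theta>1$, we can fix
$k$ large and $z_0,\eta>0$ small such that $\frac\theta2\Sigma-z\geq\eta z$ on
$[k^2/\alpha,z_0]$ for all large $\alpha$. Then \eqref{vir} implies
$$
\eta\int_{k^2/\alpha}^{z_0}zP\,\dd z\leq\frac{4k^2}\alpha+\int_{z_0}^\infty zP\,\dd z
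\leq CP(1),
$$
with $C$ independent of $\alpha$. In the last inequality we used the lower bound on
$P(1)$ and the two monotonicity properties of Step 1. Dividing by $P(1)$ and using
\eqref{tail} and the Fatou lemma, we find $\int_0^{z_0}z^{-1}\dd z<\infty$, which is
absurd.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{key}}\label{sec:app}

When $\Ee(n,u)=0$, the function $\log n$ solves the Liouville equation, which is
classically equivalent to the flatness of an $SU(2)$ connection. We write this
connection for a general pair $(n,u)$ and use the equally classical bound of holonomy
by curvature, whose proof we recall.

We take $x_0=0$ and set $B=B(0,r)$, $f=\Delta u+n$, $w=\nabla u-\nabla\log n$ and
$s=\sqrt{n/8}$. We work with the quaternions, with basis $1,\qi,\qj,\qk$ and their
multiplicative Euclidean norm.

\medskip

{\it Step 1.} Let
$$
P_1=s\,\qi-\frac{\partial_2u}4\,\qk,\qquad P_2=s\,\qj+\frac{\partial_1u}4\,\qk,\qquad
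F=\partial_1P_2-\partial_2P_1+P_1P_2-P_2P_1 .
$$
Using $\nabla s=\frac s2\nabla\log n$, we compute
$$
F=\frac s2(w_2\,\qi-w_1\,\qj)+\frac f4\,\qk,\qquad\hbox{whence}\qquad
|F|\leq\frac14\big(|f|+\sqrt n|w|\big).
$$

{\it Step 2.} For $\sigma\in[0,r]$ and $\tau\in[0,2\pi]$, let
$\xi(\sigma,\tau)=(r-\sigma+\sigma\cos\tau,\,\sigma\sin\tau)$. These circles are
tangent at $(r,0)$, and $\xi$ maps $(0,r)\times(0,2\pi)$ injectively into $B$. Set
$P_\sigma=\sum_jP_j(\xi)\partial_\sigma\xi_j$ and
$P_\tau=\sum_jP_j(\xi)\partial_\tau\xi_j$. Let $U$ solve $\partial_\tau U=UP_\tau$ with
$U(\sigma,0)=1$. Since $P_\tau$ is purely imaginary, $|U|=1$. The function
$Y=(\partial_\sigma U-UP_\sigma)U^{-1}$ satisfies
$$
\partial_\tau Y
=U\big(\partial_\sigma P_\tau-\partial_\tau P_\sigma
+P_\sigma P_\tau-P_\tau P_\sigma\big)U^{-1}
=\det(\partial_\sigma\xi,\partial_\tau\xi)\,UF(\xi)U^{-1}.
$$
At $\tau=0$ and $\tau=2\pi$ we have $P_\sigma=0$. So $Y(\sigma,0)=0$ and
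$|Y(\sigma,2\pi)|=|\partial_\sigma U(\sigma,2\pi)|$. Since $U(0,2\pi)=1$, integrating in
$\tau$ and then in $\sigma$ gives
\begin{equation}\label{hol}
|U(r,2\pi)-1|\leq\int_B|F| .
\end{equation}

{\it Step 3.} We now take $\sigma=r$, so that $\xi$ runs over $\partial B$. There,
$P_\tau=\frac r4(\partial_\nu u)\qk+p$, where $\nu$ is the outer normal and $p$ lies in
the plane $W$ spanned by $\qi$ and $\qj$, with $|p|=rs$. Let
$\Theta(\tau)=\frac r4\int_0^\tau\partial_\nu u$ and $l=\int_0^{2\pi}|p|$. By the
divergence theorem and the Cauchy-Schwarz inequality,
$$
4\Theta(2\pi)=\int_Bf-m(r)\qquad\hbox{and}\qquad
l^2\leq2\pi r\int_{\partial B}s^2=\frac\pi4\,rm'(r).
$$
The unit quaternion $h=Ue^{-\Theta\qk}$ solves $h'=h\tilde p$, where
$\tilde p=e^{\Theta\qk}pe^{-\Theta\qk}\in W$. Thus $|h(\tau)-1|\leq\int_0^\tau|p|$, and
$|h(2\pi)-1-\int_0^{2\pi}\tilde p|\leq l^2/2$. We multiply on the right by
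$e^{\Theta(2\pi)\qk}$, which preserves $W$, and project onto the orthogonal complement
of $W$. With \eqref{hol}, this gives
$$
\big|e^{\Theta(2\pi)\qk}-1\big|\leq\int_B|F|+\frac{l^2}2 .
$$
The left side is at least $\frac2\pi\dist(\Theta(2\pi),2\pi\Z)$. Therefore
$$
\dist(m(r),8\pi\Z)\leq\int_B|f|+2\pi\int_B|F|+\pi l^2
\leq3\int_B\big(|f|+\sqrt n|w|\big)+3rm'(r).
$$
The last integral is at most $r\sqrt{2\pi\Ee(n,u)}$, and $3\sqrt{2\pi}<8$.
\hfill$\square$

\end{document}
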